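\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=2cm]{geometry}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fn}{\mathfrak n}
\newcommand{\cF}{\mathcal F}\newcommand{\cQ}{\mathcal Q}\newcommand{\cY}{\mathcal Y}
\newcommand{\bi}{\mathbf i}\newcommand{\one}{\mathbf 1}\newcommand{\cb}{\mathsf b}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Res}{Res}
\setlist[enumerate]{label=\rm(\roman*),leftmargin=0.9cm}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[The product formula of type A for large multiplicities]{Positivity of the product formula for Bessel functions of type A with large multiplicity}
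\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 33C67; Secondary 33C52, 17B37, 60B20}
\keywords{Root systems, Dunkl theory, product formula, $\beta$-addition, canonical bases}

\begin{document}
\begin{abstract}
We prove that the Bessel functions associated with the root system $\mathrm A_{n-1}$ satisfy a positive product formula for every real multiplicity $k\ge k_0(n)$. The threshold depends only on the rank, and the arguments are arbitrary. This settles R\"osler's conjecture in type A, or equivalently the positivity conjecture for the $\beta$-addition of spectra, for a half-line of parameters in every rank. The proof rests on an asymptotic formula for Selberg type integrals attached to quivers, whose relative error is uniform up to the boundary of the Horn cone.
\end{abstract}
\maketitle

\section*{Introduction}
Let $J_k$ be the Bessel function of the root system $\mathrm A_{n-1}\subseteq\R^n$ with multiplicity $k>0$, and let $C_+=\{a\in\R^n\mid a_1\ge\dots\ge a_n\}$. For $k=\frac12,1,2$ the functions $J_k(\cdot,z)$ are the spherical functions of the Cartan motion group of $GL_n(\mathbb F)$ with $\mathbb F=\R,\C,\mathbb H$, cf.\ \cite[Section 2]{B24}. They therefore satisfy
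\begin{equation}\label{PF}\tag{$*$}
J_k(a,z)J_k(b,z)=\int_{C_+}J_k(c,z)\,\mathrm d\mu^k_{a,b}(c),\qquad z\in\C^n,
\end{equation}
where $\mu_{a,b}^k$ is the law of the spectrum of a sum of two independent invariant matrices with spectra $a$ and $b$.

A central theme of Dunkl theory is to carry such properties of spherical functions over to continuous multiplicities. This has been achieved for the Helgason--Johnson theorem \cite{NPP14,B24} and for the Harish-Chandra integral \cite{R99,MS26}, but not for the product formula. R\"osler \cite{R03} conjectured that \eqref{PF} always holds with a probability measure; see \cite{RV04} for the trigonometric version. With $\beta=2k$, this is the positivity conjecture for the $\beta$-addition of random matrices, cf.\ \cite{GM20}, \cite[Conjecture 1.3]{BCG22} and \cite{KX24}. It is a continuous analogue of Stanley's conjecture on products of Jack polynomials \cite{St89}. Positive formulas are known for radial functions \cite{R03}, for a factor of rank one \cite{A14}, for the compact $\mathrm A_2$ case in a range of multiplicities \cite{BZ}, and for series of types B and BC whose multiplicity on $e_i\pm e_j$ is $\frac12$, $1$ or $2$ \cite{R07,R10}. To our knowledge, no published result gives \eqref{PF} for $n\ge4$ and any $k\notin\{\frac12,1,2\}$.

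Denote by $\mathrm{Horn}(a,b)\subseteq C_+$ the polytope of spectra of sums of Hermitian matrices with spectra $a$ and $b$.

\begin{main}
For each $n$ there is $k_0(n)<\infty$ such that for all real $k\ge k_0(n)$ and all $a,b\in C_+$, formula \eqref{PF} holds with a unique probability measure $\mu^k_{a,b}$ supported in $\mathrm{Horn}(a,b)$. If $(a,b)$ lies outside finitely many hyperplanes, then $\mu^k_{a,b}$ has a density on $\mathrm{Horn}(a,b)$ and its support is the whole polytope.
\end{main}

Thus $\delta_a*\delta_b=\mu^k_{a,b}$ defines a continuous family of commutative, probability preserving convolution algebras on $C_+$. Our constant $k_0(n)$ is not effective. We prove nothing for $k<k_0(n)$ or for the Heckman--Opdam hypergeometric function.

The density of $\mu^k_{a,b}$ is an oscillatory integral attached to a star-shaped quiver. We insert a Gaussian factor and embed the integral into a linear system with symmetric coefficients. Lusztig's canonical basis then yields a Riemann--Hilbert problem in the variable $k$, and with it an asymptotic expansion with uniform absolute error. The main difficulty is that the density is arbitrarily small near the boundary of the Horn cone. To obtain one threshold for all spectra, we determine the size of the leading coefficient everywhere and show that the error is uniformly smaller.

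Several ideas come from the theory of Knizhnik--Zamolodchikov equations. Our integrals and differential equations are variants of those in \cite{SV91,FMTV00}. The appearance of Bethe vectors in their asymptotics is due to \cite{RV95}, the use of self-adjointness for reality to \cite{MTV09}, and the reproduction of critical points to \cite{MV04}. Canonical bases were related to cycles of integration in \cite{FKV97}.

The paper is arranged as follows. Section 1 introduces the linear system and bounds its Bethe vectors. Section 2 contains the uniform expansion for large $k$, and Section 3 the necessary facts on differential equations. The leading coefficient is estimated in Section 4. In Section 5 we remove the Gaussian factor, and in Section 6 we deduce the Main Theorem.

\section{Master functions and Bethe vectors}
Fix a finite quiver without oriented cycles or multiple edges. Its Cartan form is given on the simple roots by $(\alpha_u,\alpha_u)=2$, by $(\alpha_u,\alpha_{u'})=-1$ for adjacent vertices $u\sim u'$, and by $0$ otherwise. Let $d$ be a dimension vector and put $N=|d|=\sum d_u$, $d!=\prod d_u!$ and $\nu=N-\frac12(d,d)$. Vertices with $d_u=0$ are deleted.

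Colour $I=\{1,\dots,N\}$ by vertices $u(i)$, using $u$ exactly $d_u$ times, and put $A_{ij}=(\alpha_{u(i)},\alpha_{u(j)})$. \emph{Symmetric} means invariant under the colour preserving permutations, and $\fa\subseteq\R^N$ is the space of symmetric vectors. We write $\xi(B)=\sum_{i\in B}\xi_i$ and $\partial_B=\sum_{i\in B}\partial/\partial t_i$. For $\theta\in\fa$ we also write $\theta(\beta)=\theta(B)$ if $B$ has colour content $\beta$. The master function is
$$\Psi(t)=\log\Phi(t)+\ip{\theta,t}+\tfrac12\ip{t,t},\qquad \Phi(t)=\prod_{i<j}(t_i-t_j)^{A_{ij}},$$
and $\Phi$ has degree $-\nu$. We abbreviate $\Res(t)=\prod_{i<j,\,A_{ij}=-1}(t_i-t_j)$.

Let $\fn$ be the positive part of the real contragredient Lie algebra of the matrix $(A_{ij})$, cf.\ \cite[Chapters 1, 2]{K90}. It has generators $e_i$ and a contravariant form with $(e_i,e_j)=\delta_{ij}$, for which $\operatorname{ad}e_i$ is adjoint to the lowering operator $\operatorname{ad}\bar e_i$. Let $\fn_B$ be the part which is multilinear in the $e_i$, $i\in B$. With $\pi$ running over the set partitions of $I$, put
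$$\widehat\cF=\bigoplus_\pi\bigotimes_{B\in\pi}\fn_B,\qquad \one=e_1\otimes\dots\otimes e_N.$$
We equip $\widehat\cF$ with the bilinear form $\ip{\cdot,\cdot}$ induced by the forms $|B|(\cdot,\cdot)$ on $\fn_B$.

Polarization identifies the symmetric part of $\fn_B$ with a root space of the Kac--Moody algebra of the quiver, and multiplies the contravariant form by a positive constant \cite{SV91}. On these root spaces the form is positive definite \cite[Theorem 11.7]{K90}. Hence \emph{the symmetric part $\cF$ of $\widehat\cF$ is Euclidean}. Its dimension is that of the degree $d$ part of the enveloping algebra of the positive Kac--Moody subalgebra.

Summing over the orderings of $B$, define
$$\omega_B(t)=\sum\frac{e_{i_1}\cdots e_{i_r}}{(t_{i_1}-t_{i_2})\cdots(t_{i_{r-1}}-t_{i_r})},\qquad \Omega_\pi=\bigotimes_{B\in\pi}\omega_B,\qquad\Omega=\sum_\pi\Omega_\pi.$$
For $\xi\in\C^N$ put $\mu_B=\xi(B)/|B|$. Let $D_\xi(\theta)$ act on the summand $\pi$ by the scalar $\sum_{B\in\pi}\mu_B\theta(B)$. Let $L_\xi$ be the sum, over all pairs of blocks $\{B,B'\}$, of the maps
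$$x\otimes x'\mapsto\frac{|B||B'|}{|B|+|B'|}(\mu_B-\mu_{B'})[x,x'].$$
The operators $H_\xi(\theta)=-D_\xi(\theta)+L_\xi+L_\xi^*$ are symmetric, and they preserve $\cF$ if $\xi,\theta\in\fa$.

\begin{lemma}\label{Ward}
We have $\omega_B\in\fn_B$ and $\ip{\xi,t}\Omega-H_\xi\Omega=\sum_\pi\sum_{B\in\pi}\mu_B(\partial_B\Psi)\Omega_\pi$.
\end{lemma}
\begin{proof}
If $\xi(C)=0$, summation by parts gives
\begin{equation}\label{join}
\sum_{i\in C}\xi_it_i\cdot\omega_C=\sum_{C=B\sqcup B'}\xi(B)[\omega_B,\omega_{B'}],
\end{equation}
with a sum over unordered pairs. By induction, $\omega_C$ is a Lie element. Put $\phi_{B,B'}=-\sum_{i\in B,j\in B'}A_{ij}/(t_i-t_j)$. If $i$ is inserted into an ordering of $C\setminus i$, the relative coefficients of the positions before $j$ add up to $1/(t_i-t_j)$, and those of all positions to $0$. Hence $[\bar e_i,\omega_C]=\phi_{i,C\setminus i}\,\omega_{C\setminus i}$. This is the case $|B|=1$ of
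\begin{equation}\label{split}
(\omega_{B\sqcup B'},[x,x'])=\phi_{B,B'}(\omega_B,x)(\omega_{B'},x').
\end{equation}
The general case follows from the Jacobi identity, as $\phi$ is antisymmetric and biadditive. Now compute $L_\xi\Omega$ from \eqref{join} with $\xi-\mu_C$ in place of $\xi$, compute $L_\xi^*\Omega$ from \eqref{split}, and use $\partial_B\Psi=\theta(B)+t(B)-\sum_{B'}\phi_{B,B'}$.
\end{proof}

Let $\Omega^s\in\cF_\C$ be the symmetrization of $\Omega$. At a critical point of $\Psi$ it is a joint eigenvector of the $H_\xi$, $\xi\in\fa$, with $\ip{\one,\Omega^s}=1$. Although $\Omega^s$ has poles, the following holds.

\begin{proposition}\label{bounded}
If $(\theta,\lambda)$ ranges over a bounded subset of $\fa_\C\times\C$, then $\Omega^s(t)$ is bounded on the critical points $t$ with distinct coordinates of $\log\Phi+\ip{\theta,t}+\frac\lambda2\ip{t,t}$.
\end{proposition}
\begin{proof}
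The residue of $\omega_B$ at $t_i=t_j$ arises from $\omega_{B\setminus i}$ by substituting $[e_i,e_j]$ for $e_j$. By symmetry and the Serre relations, each component of $\Omega^s$ therefore equals $g/\Res$, where $g$ is \emph{admissible}: it is symmetric, holomorphic, and vanishes if $t_i=t_{i'}=t_j$ with $i\neq i'$ and $u(i)=u(i')\sim u(j)$. We prove the following local statement, for any $d$. Suppose that $t$ has distinct coordinates in a compact subset of a disc $\mathbb D$ and is critical for $\log\Phi+\sum U_{u(i)}(t_i)$, where the $U_u'$ are holomorphic and uniformly bounded on $\mathbb D$. Then
\begin{equation}\label{local}
|g(t)|\le C\,|\Res(t)|\sup\nolimits_{\mathbb D^N}|g|\qquad\text{for all admissible }g.
\end{equation}
This suffices. Indeed, a sequence of critical points has a subsequence which splits into clusters of bounded diameter at diverging distances. Summing the critical point equations over a cluster shows that $\lambda t_i$ is bounded. So \eqref{local} applies to one cluster after the other.

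By interpolation we may take the $U_u$ to be polynomials of a fixed large degree with bounded coefficients. Let $T$ be the space of all tuples $U$ of such degree. Put $y_u(z)=\prod_{u(i)=u}(z-t_i)$, and let $\mathcal C$ be the closure of the set of critical pairs $(y,U)$. The equations are linear in $U$, so $\mathcal C$ is irreducible of dimension $\dim T$. They state that no
$$\varphi_u=e^{-U_u}y_u^{-2}\prod\nolimits_{u'\sim u}y_{u'}$$
has a residue. This condition makes sense for holomorphic $y_u$ with simple zeros, distinct for adjacent colours. For a generic primitive $F$ of $\varphi_u$ it is preserved by $y_u\mapsto y_uF$. In fact $\varphi_u$ becomes $-(1/F)'$, and for $u'\sim u$ the function $\varphi_{u'}$ is multiplied by $F$, whose derivative vanishes at the zeros of $y_{u'}$. Consequently, locally uniform limits of critical pairs are preserved for every primitive $F$.

Consider such a limit whose $y_u$ vanish to the orders $\beta_u$ at $z=0$. Then $\varphi_u$ is $z^{-(\beta,\alpha_u)}$ times a unit. Let $Z_\beta$ be the Zariski closure of the set of all jets of these units, of a fixed high order. Multiplying the equations of the colliding variables by $t_i$ and summing gives $(\beta,\beta)=2|\beta|$. So if $\beta\ne0$, there is $u$ with $m=(\beta,\alpha_u)>0$, and $m\ge2$ because $\varphi_u$ has no residue. Replacing $y_u$ by $y_uF$ changes $\beta$ into $\beta'=\beta-(m-1)\alpha_u$. It defines a map $Z_\beta\times\C\to Z_{\beta'}$, where $\C$ is the constant of integration. This map is injective, since $-1/F$ is the primitive of the new $\varphi_u$ which vanishes at $0$. Hence $\operatorname{codim}Z_\beta\ge\ell(\beta)$, the number of steps by which this procedure reduces $\beta$ to $0$.

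The jets of $U$ at distinct points are independent. So the points of $\mathcal C$ with root types $\beta^1,\dots,\beta^s$ form a set of codimension at least $\sum(\ell(\beta^l)-1)$. The types with $\ell\le2$ are $\alpha_u$, $\alpha_u+\alpha_{u'}$ for distinct non-adjacent vertices, and $2\alpha_u+\alpha_{u'}$ for $u\sim u'$. Only the last one meets a pole. There $g$ lies in the ideal generated by $t_i+t_{i'}-2t_j$ and $(t_i-t_j)(t_{i'}-t_j)$, while the equation for $t_j$ bounds $(t_i-t_j)^{-1}+(t_{i'}-t_j)^{-1}$. Thus $g/\Res$ is holomorphic in codimension one on the normalization of $\mathcal C$, and hence locally bounded. The Banach--Steinhaus theorem gives \eqref{local}.
\end{proof}

\section{The canonical solution for large multiplicity}
For an ordering $\sigma$ of $I$ and $k\neq0$ with $|\arg k|\le\pi$, put
$$X_\sigma(k,\theta)=\frac{1}{(2\pi)^{N/2}i^{N}}\int\Omega(t)e^{k\Psi(t)}\,\mathrm dz,\qquad t=z/\sqrt k.$$
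The $z_j$ run over vertical lines with $\Re z_{\sigma(1)}>\dots>\Re z_{\sigma(N)}$. Each difference in $\Phi$ is written in this order, with the principal logarithm of the difference of the $z_j$. As $\partial_B\Omega_\pi=0$ for $B\in\pi$, Lemma \ref{Ward} gives
\begin{equation}\label{system}
\partial_\xi X=kH_\xi(\theta)X.
\end{equation}
By repeated differentiation, the integral of $p(t)e^{k\Psi}$ for a polynomial $p$ equals $\ell_p(X_\sigma)$, where the linear form $\ell_p$ is polynomial in $\theta$ and $1/k$.

Put $q=e^{i\pi k}$, and let $A(\sigma,\tau)$ be the sum of the $A_{ij}$ over the pairs ordered differently by $\sigma$ and $\tau$. Then
\begin{equation}\label{gram}
\ip{X_\sigma(k,\theta),X_\tau(e^{i\pi}k,\theta)}=q^{A(\sigma,\tau)},\qquad-\pi\le\arg k\le0.
\end{equation}
Indeed, the left side is independent of $\theta$ by \eqref{system}. Take $k>0$ and let $\theta\to\infty$ along a ray on which $-\theta_{\sigma(j)}$ is strictly decreasing in $j$. Both integrals concentrate at $t=-\theta$, where $\Omega\to\one$. The second one is taken over horizontal lines, and each inverted pair contributes the phase $q^{A_{ij}}$.

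From now on $\theta\in\fa$. For a word $\bi=(u_1,\dots,u_N)$ of content $d$, let $X_\bi=d!^{-1/2}\sum X_\sigma\in\cF_\C$, summed over the orderings with this colour sequence. We use the following facts on Lusztig's algebra $\mathbf f$ with generators $\vartheta_u$ and parameter $q$, see \cite[Chapters 1, 13, 14, 33]{L93}.
\begin{enumerate}
\item $\dim\mathbf f_d=\dim\cF$. The right side of \eqref{gram}, summed over the matchings of two words $\bi,\mathbf j$, is $(1-q^{-2})^N(\vartheta_\bi,\vartheta_{\mathbf j})$.
\item The canonical basis of $\mathbf f_d$ is bar invariant and spans the same $\Z[q^{\pm1}]$-module as the monomials in divided powers. It satisfies $(\cb,\cb')\in\delta_{\cb\cb'}+q^{-1}\Z[[q^{-1}]]$.
\item Its elements are simple equivariant perverse sheaves on the space of representations of dimension $d$, and multiplication is induction. We let the first factor describe the subrepresentation. The constant sheaf is $\cb_d=\prod\vartheta_u^{(d_u)}$, where heads of arrows precede tails.
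\end{enumerate}
On the imaginary axis, \eqref{gram} computes a positive definite Hermitian product. So $\vartheta_\bi\mapsto X_\bi$ extends linearly to $\mathbf f_d$. Moving the lines of $r$ consecutive equal letters onto one line produces the factor $[r]_q!$, and $\Omega^s$ has no poles there. Thus a divided power corresponds to variables on a common line, with weight $\prod|t_i-t_j|^{2k}$. In particular, the $X_\cb$ are holomorphic and of exponential type for $\Re k\ge0$, $k\ne0$, and $\overline{X_\cb(k)}=X_\cb(\bar k)$. Moreover,
\begin{equation}\label{ortho}
\ip{X_\cb(k),X_{\cb'}(-k)}=\delta_{\cb\cb'}+O(e^{-\pi|k|}),\qquad k\in i\R,\ |k|\to\infty.
\end{equation}
For small $\kappa>0$ we may move the horizontal lines in the scalar integrals for $X_\tau(e^{i\pi}\kappa)$ to the real axis. By \eqref{gram} the $X_\bi(e^{i\pi}\kappa)$ span $\cF_\C$. Hence every $\cF_\C$-valued solution $Z$ of \eqref{system} with $k=-\kappa$ satisfies
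\begin{equation}\label{real}
\ell_p(Z)=\Big(\frac\kappa{2\pi}\Big)^{N/2}\sum_\sigma\ip{X_\sigma(\kappa),Z}\int_{t_{\sigma(1)}>\dots>t_{\sigma(N)}}p\,|\Phi|^{-\kappa}e^{-\kappa\ip{\theta,t}-\kappa|t|^2/2}\,\mathrm dt.
\end{equation}

Recall from \cite{Bo54} that a function of exponential type in $\Re k\ge0$ which is bounded by $1$ on $i\R$ is bounded by $e^{s\Re k}$, where $s$ is its type along $\R_+$. These types add under multiplication, and a non-zero function of this kind cannot vanish on an arithmetic progression.

\begin{lemma}
The determinant of $(X_\cb(k))_\cb$ has finitely many zeros in $\Re k\ge0$. They are independent of $\theta$, and the inverse matrix is of exponential type.
\end{lemma}
\begin{proof}
By \eqref{system} we may take $\theta=0$. If $Z$ in \eqref{real} is annihilated by $\ell_{\Res\cdot p}$ for all symmetric $p$, then all $\ip{X_\sigma(\kappa),Z}$ vanish, so $Z=0$. Hence these forms span the dual of $\cF_\C$ for one value of $k$, and thus for all but finitely many. Now $\Res\cdot\,\Phi$ is, up to sign, a symmetric polynomial $\mathrm{Disc}$. Therefore the integral of $\Res\cdot\, p$ at $k+1$ equals that of $\mathrm{Disc}\cdot p$ at $k$, up to non-zero factors which depend separately on the divided power monomial and on the homogeneous polynomial $p$. So outside a finite set, a zero at $k$ forces a zero at $k+1$.

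Near $k=0$ the determinant is $k^{r/2}k^{ck}$ times a holomorphic function, so zeros do not accumulate there. Infinitely many zeros would thus give a progression of zeros, which is impossible by \eqref{ortho}. The last claim follows from \eqref{ortho} and the Poisson representation of the logarithm of the modulus of the determinant.
\end{proof}

Put $X=X_{\cb_d}$, and define $Y(k)$ for $\Re k\le0$ by $\ip{X_\cb(-k),Y(k)}=\delta_{\cb\cb_d}$. Then $Y$ solves \eqref{system}. By \eqref{ortho}, $X$ and $Y$ are bounded far out on $i\R$ and $X-Y=O(e^{-\pi|k|})$ there, uniformly in $\theta$.

Consider functions $\varphi$ which are holomorphic on $\{|k|\ge r,\ \Re k\ne0\}$ for some $r$, and continuous up to both sides of $i\R$ with a jump $O(e^{-|k|})$. If $\Gamma$ is the oriented boundary of this domain, the two sides of each half-axis being taken together, then
\begin{equation}\label{cauchy}
\varphi(k)=\mathcal E\varphi(k)+\frac1{2\pi i}\int_\Gamma\frac{\varphi(k')}{k'-k}\,\mathrm dk'
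\end{equation}
with an entire function $\mathcal E\varphi$. Let $\cQ$ be the class of polynomially bounded $\varphi$. For these, $\mathcal E\varphi$ is a polynomial, which is constant if $\varphi$ is bounded. So $\varphi\in\cQ$ has an asymptotic Laurent series in $1/k$, the same for $k\to\pm\infty$. \emph{This series determines $\varphi$.} Indeed, if it vanishes, \eqref{cauchy} gives $|\varphi|\le C^jj!\,|k|^{-j}$ for all $j\geq1$ on $|\Re k|\ge r+1$, and exponential decay in a half-plane forces $\varphi=0$. A family is \emph{bounded in $\cQ$} if it is uniformly bounded, with a common $r$ and a common bound for the jump. Its expansions are then uniform.

\begin{theorem}\label{RH}
There is a real-analytic $S:\fa\to\R$ such that
$$m=e^{-kS}X\quad(\Re k>0),\qquad m=e^{-kS}Y\quad(\Re k<0)$$
is bounded in $\cQ$ for $\theta\in\fa$, and is bounded in $\theta$ for every $k$ outside a finite set. Write $v=m(\infty)$ and $\Pi=m(k)\otimes m(-k)\sim\sum\Pi_jk^{-j}$. Then $v$ is a real unit vector, and $v$, $\nabla S$ and all $\Pi_j$ are analytic and semialgebraic. The function $w=\ip{\one,v}$ is positive, and $\lambda^{N-1}w(\theta/\sqrt\lambda)^{-2}$ is integral over $\C[\theta,\lambda]$.
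\end{theorem}
\begin{proof}
The operator $\Pi$ does not involve $S$. It has rank one and trace one, and solves $\partial_\xi\Pi=k[H_\xi,\Pi]$. We first bound it on an open set of $\theta$.

Let $\theta=R\theta_*$, where $-\theta_*$ decreases strictly along the order of the vertices in $\cb_d$. On $\cF$, the largest eigenvalue of $D_{\theta_*}(\theta_*)$ is simple with eigenvector $\one$, because $r\alpha_u$ is not a root for $r\ge2$. So for $R\ge R_0$ the lowest eigenvalue of $H_{\theta_*}(R\theta_*)$ is simple with gap at least $1$, and has a unit eigenvector $v_0\to\one$ with $|v_0'|\le1$. For large $k>0$ write $X(k)=\alpha v_0+X^\perp$ and $Y(-k)=\alpha^\vee v_0+Y^\perp$. The ratio $\rho=|X^\perp|/|\alpha|$ satisfies $\rho'\ge k\rho-1-\rho^2$. Shifting the contours to $\Re t=-\theta$ shows $X/|X|\to\one$ as $R\to\infty$. Hence $\rho\le2/k$ and $\alpha>0$ for all $R\ge R_0$. Since $\ip{X(k),Y(-k)}=1$, the function $\zeta=\alpha|Y^\perp|$ satisfies $|\alpha\alpha^\vee-1|\le\rho\zeta$ and $\zeta'\le-k\zeta/2+1$. Also $\zeta(R_0)\le e^{Ck}$. Therefore $\Pi\to v_0\otimes v_0$ as $k\to\infty$, once $R$ is large. All constants are locally uniform in $\theta_*$. So $\Pi$ is bounded and $\mathcal E\Pi$ is constant in $k$, for $\theta$ in an open set.

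The jump of $\Pi$ solves the same differential equation. It is therefore $O(e^{-|k|})$ also for complex $\theta$ near $\fa$, locally uniformly. By \eqref{cauchy}, $\mathcal E\Pi(k)$ is real-analytic in $\theta$. Thus it is constant in $k$ for \emph{all} $\theta$, and $\Pi$ has type zero everywhere. Its limit $\Pi_0$ is a real symmetric projection of rank one, since $\Pi(-k)=\Pi(k)^T$.

Let $S$ be the largest type of a component of $X$. Then $Y(-k)$ has type $-S$. From $\partial_\xi\log|X|=k\ip{X,H_\xi X}/|X|^2$ we get $\partial_\xi S=\operatorname{tr}(H_\xi\Pi_0)$. The bounds on $i\R$, the poles, and the order of growth at $0$ do not depend on $\theta$. The Phragm\'en--Lindel\"of principle now bounds $m$ uniformly, and $\Pi_0=v\otimes v$.

On the open set above $v=v_0$ is algebraic. The relations $\partial_\xi\Pi_j=[H_\xi,\Pi_{j+1}]$ and $\Pi^2=\Pi$ determine the $\Pi_j$ algebraically there. By analyticity they are semialgebraic on $\fa$. Finally, for large $R$ there is a critical point $t$ of $\Psi$ near $-\theta+i\cdot(\text{Hermite zeros})$, by the implicit function theorem. The eigenvector $\Omega^s(t)$ is close to $\one$, so it equals $v/w$. After rescaling $t$, we obtain
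$$\lambda^{N-1}w(\theta/\sqrt\lambda)^{-2}=\sum\nolimits_\pi\lambda^{|\pi|-1}\ip{\Omega^s_\pi(t),\Omega^s_\pi(t)}$$
at a critical point as in Proposition \ref{bounded}. All algebraic conjugates have this form and are locally bounded. This proves integrality. In particular $w$ never vanishes, and it is positive on the open set.
\end{proof}

\section{Bounded solutions near a singular point}
\begin{lemma}\label{smooth}
Let $y(k,x)$ be a uniformly bounded solution of $y'=k(\Lambda(x)+B(k,x))y$ for $x\in(0,1]$ and large real $k$. Assume that each $x$-derivative of $B$ is uniformly bounded. Assume that $\Lambda$ is diagonal with entries $0$ or $\pm1/\epsilon(x)$, where each $\epsilon$ is analytic on $[0,1]$ and vanishes exactly at $0$. Then $|y^{(i)}|\le k^{M_i}$ for $k\ge k_i$, with constants depending only on $\Lambda$ and the given bounds. If $y$ has a uniform asymptotic expansion in powers of $1/k$, this expansion holds in every $C^L[0,1]$.
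\end{lemma}
\begin{proof}
We use induction on $i$ and write $K$ for varying powers of $k$. The equation gives $|y^{(i)}|\le Kx^{-r}$ for some $r\in\N$. The components with $\Lambda$-entry $0$ are at most $K$ by induction. Any other component $z$ of $y^{(i)}$ satisfies
$$\epsilon z'+(i\epsilon'\mp k)z=O\big(K(1+x|y^{(i)}|)\big)=O(Kx^{1-r}).$$
For the upper sign we integrate from $x=1$. For the lower sign we integrate from $x=0$, since for large $k$ the homogeneous solutions grow faster than $x^{-r}$. In both cases $|z|\le Kx^{1-r}$. After $r$ repetitions we obtain the first claim.

A fixed linear combination $\tilde y(k)$ of $y(k),\dots,y(Mk)$ equals $y_0+O(k^{-M})$, where $y_0$ is the leading coefficient. Interpolation between $C^0$ and $C^{2L}$ shows that $\tilde y(2^jk)$ converges in $C^L$ if $M$ is large. So $y_0$ is smooth. Repeating this with $k(y-y_0)$ shows that all coefficients are smooth, and the same interpolation estimates the remainders.
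\end{proof}

\begin{proposition}\label{frob}
Let $H(x)$ be real symmetric, analytic on $(0,1]$ and meromorphic at $0$. Let $y$ solve $y'=kHy$ and be bounded in $\cQ$. For $\Re k\ne0$ outside a countable real set, and wherever $y$ is holomorphic in $k$ and bounded in $x$, there is an expansion
$$y\sim\sum_E\sum_{r\ge0}y_{E,r}(k)\,x^{r+kE}\qquad(x\to0).$$
Here $E$ runs over finitely many real numbers with $E\Re k\ge0$, and the coefficients are holomorphic.
\begin{enumerate}
\item For $E\ne0$, $y_{E,r}$ extends continuously to $i\R$ for large $|k|$ and is $O(e^{-|k|/2})$ there.
\item We have $y_{0,r}\in\cQ$, with $e^{-|k|/2}$ allowed as the bound for the jump, and $y_{0,0}$ obeys the same bounds as $y$.
\item The coefficients of the expansion of $y$ in $1/k$ are smooth on $[0,1]$. Their $r$-th Taylor coefficients at $0$ form the asymptotic series of $y_{0,r}$.
\end{enumerate}
\end{proposition}
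The weaker bound for the jump has no effect on the properties of $\cQ$, and we do not distinguish it.
\begin{proof}
By Rellich's theorem, $H$ is diagonalized near $0$ by an analytic orthogonal matrix. The system takes the form in Lemma \ref{smooth}, with $\Lambda$ the polar part of the eigenvalues. There is a formal series $G=1+O(x)$ which transforms it into $z'=k\Lambda z$. Its coefficients are found entrywise by dividing by $k$ or by numbers $r-k(E-E')$, so they are rational in $k$ with real poles. A high truncation of $G$ gives $z'=k\Lambda z+O(x^M)$.

Components with a higher order pole in $\Lambda$ are then $O(x^M)$ for $\Re k\ne0$. A component with entry $E/x$ equals $\psi(k)x^{kE}+O(x^M)$, where $\psi$ is holomorphic and continuous up to $i\R$. On $i\R$ it is the limit of $x^{-kE}$ times the corresponding component of $y$, so it inherits the bound for the jump. If $E\Re k<0$, then $\psi=0$ by boundedness. If $E=0$, then $\psi$ is the limit of that component of $y$ for all $k$. This proves the expansion together with (i) and (ii). For large real $k$ the $y_{0,r}(k)$ are the Taylor coefficients of $y$, so (iii) follows from Lemma \ref{smooth}.
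\end{proof}

\section{Sharp estimates for the leading coefficient}
Call a dimension vector $\beta$ \emph{generic} if every representation of dimension $d$ has a subrepresentation of dimension $\beta$. Call a word generic if every representation has a composition series of that type. A general representation $M$ has no other types. The coefficient $c_\bi$ of $\cb_d$ in $\vartheta_\bi$ is the graded multiplicity of the constant sheaf in the direct image from the variety of composition series. So $c_\bi\in\N_0[q^{\pm1}]$ is bar invariant, and it is non-zero exactly for generic $\bi$.

Let $P$ be the least concave function on $[0,N]$ with $P(|\beta|)\ge-\theta(\beta)$ for all generic $\beta$. Put
$$\bar t_j=P(j)-P(j-1),\qquad\bar g_j=\bar t_j-\bar t_{j+1}\ge0,\qquad\varepsilon(\beta)=P(|\beta|)+\theta(\beta)\ge0.$$
For a generic word with partial sums $\beta_j$, write $\varepsilon_j=\varepsilon(\beta_j)$ and define
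$$h_\bi=\prod_{j<N}(1+\varepsilon_j)^{-1},\qquad h=\max_\bi h_\bi.$$

\begin{theorem}\label{size}
We have $w\asymp h$ on $\fa$, and $|\Pi_j\one|\le C_jh$ for all $j$.
\end{theorem}

Both $w$ and $h$ are unchanged by adding a constant to $\theta$, so we may assume $\theta(d)=0$. All functions involved are semialgebraic. By curve selection \cite{BCR98} it suffices to work along a curve $\theta(x)$, $x\to0$, on which they are meromorphic in $x$. Their order at $x=0$ is denoted by $\ord$. Proposition \ref{frob} applies to $m$ along the curve. We put
$$\delta=\min\{\theta(\beta)\mid\beta\text{ generic},\ \beta\notin\mathbb Qd\}.$$
If there is no such $\beta$, then $d$ is a multiple of a simple root and there is nothing to prove.

\begin{lemma}\label{flags}
Let $M'\subseteq M$ satisfy $\varepsilon(M')=0$.
\begin{enumerate}
\item Every composition series of $M$ can be replaced by one through $M'$ whose numbers $\varepsilon_j$ are, after a permutation, at most the old ones. Members comparable with $M'$ are retained.
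\item If $M''\ne M'$ has the same total dimension $j$, then $\varepsilon(M'')\ge\bar g_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By concavity, $\varepsilon(M'\cap M'')+\varepsilon(M'+M'')\le\varepsilon(M'')$ for every $M''$. In case (ii) we may subtract $\bar g_j$ on the right. For (i), use the members $M_j\cap M'$ and $M_j+M'$. At each step exactly one of the two grows.
\end{proof}

In particular, each vertex of $P$ belongs to a unique subrepresentation with $\varepsilon=0$. These form the Harder--Narasimhan filtration.

Put $f=\ip{\one,m}$ and $\cY=\ip{\one,Y(-\kappa)}=e^{-\kappa S}f(-\kappa)$ for small $\kappa>0$. With $g_j=t_j-t_{j+1}$ and $t_j$ of colour $u_j$, summation by parts in \eqref{real} gives
\begin{equation}\label{positive}
\cY=\sqrt{d!}\Big(\frac\kappa{2\pi}\Big)^{N/2}e^{\kappa|\bar t|^2/2}\sum_\bi c_\bi(e^{i\pi\kappa})\int_{g>0}|\Phi|^{-\kappa}e^{-\kappa|t-\bar t|^2/2-\kappa\sum\varepsilon_jg_j}\,\mathrm dt.
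\end{equation}
The coefficients of the generic words are positive. Since $|\Phi|^{\pm\kappa}\le C\prod(g_j^{C\kappa}+g_j^{-C\kappa})$, the integral for $\bi$ is
\begin{equation}\label{words}
O(x^{-C\kappa}h_\bi),\quad\text{and at least }c\,x^{C\kappa}h_\bi\text{ if $\bi$ passes through all vertices of $P$}.
\end{equation}
The constant $C$ in the exponent depends on the curve but not on $\kappa$.

\begin{lemma}\label{upper}
Along the curve, $S=-\frac12|\bar t|^2+O(\log x)$. Let $p$ be one of the following: $p=1$; a power of $\ip{\xi,t}$ with $\xi\in\fa$, if $\bar t$ is bounded; or a power of $\delta^2\ip{t^\circ,t^\circ}$, if $\delta\ge1$ and no generic $\beta\neq0,d$ lies in $\mathbb Qd$. Here $t^\circ$ is the projection of $t$ orthogonal to $(1,\dots,1)$. Then every non-zero term $x^{r+kE}$ in the expansion of $\ell_p(m)$ for $\Re k<0$ has $r\ge\ord h$. All coefficients of the expansion of $\ell_p(m)$ in $1/k$ are $O(h)$.
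\end{lemma}
\begin{proof}
As $w\ne0$, the expansion of $f(-\kappa)$ is non-zero, so $f(-\kappa)$ behaves like a power of $x$. Now \eqref{positive} and \eqref{words} give the formula for $S$. The upper bound in \eqref{words} is unaffected by inserting $p$; in the last case $\delta|t^\circ|\le C\sum\varepsilon_jg_j$. Hence $r+\kappa|E|\ge\ord h-C\kappa$ for generic small $\kappa$. Let $\kappa\to0$ and apply Proposition \ref{frob}(iii).
\end{proof}

This proves the upper bounds in Theorem \ref{size}. The next lemma uses the integrality of $w^{-2}$.

\begin{lemma}\label{harnack}
\begin{enumerate}
\item For each $\rho$, the gradient of $\log w$ is bounded on $\{\theta(d)=0,\ \delta\ge-\rho\}$.
\item If no generic $\beta\ne0,d$ lies in $\mathbb Qd$, then $|N-1+\ip{\theta,\nabla\log w}|\le C\delta^{-2}$ for $\delta\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue along a curve. Add $\mu p$ to $\Psi$, with $p=\ip{\xi,t}$ in (i) and $p=\frac12\delta^2\ip{t^\circ,t^\circ}$ in (ii). By a shift or a rescaling, the scalar integral has an expansion $e^{kS_\mu}(w_\mu+O(1/k))$, which can be differentiated in $\mu$ by \eqref{cauchy}. Here
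$$w_\mu=w(\theta+\mu\xi)\quad\text{or}\quad w_\mu=\lambda^{(1-N)/2}w(\theta/\sqrt\lambda),\ \ \lambda=1+\mu\delta^2.$$
We must bound $\partial_\mu\log w_\mu$ at $\mu=0$. By Lemma \ref{upper}, all coefficients of
$$h^{-1}e^{k(S_\mu-S_0)}(w_\mu+O(1/k)),$$
as a formal series in $\mu$ and $k^{\pm1}$, are bounded as $x\to0$. Write $S_\mu-S_0=\sum s_j\mu^j$, and suppose that $s_1,\dots,s_{j-1}$ are bounded. After dividing by their exponential, the coefficient of $\mu^{jM}k^M$ is $s_j^Mw/(M!\,h)$. It is bounded for every $M$, while $w/h$ is bounded below by a power of $x$. So $s_j$ is bounded. Consequently all Taylor coefficients of $G=w_\mu/h$ are bounded.

By Theorem \ref{RH}, $1/G$ is a polynomial in $G$ and $\mu$ with coefficients meromorphic in $x$. So the orders of its Taylor coefficients are bounded below. For $s>0$, the Gauss valuation $\operatorname{val}_s(\sum G_j\mu^j)=\min_j(\ord G_j+js)$ is additive on products. Both $\operatorname{val}_sG$ and $\operatorname{val}_s(1/G)$ are non-decreasing in $s$, and their sum is zero. Hence $\operatorname{val}_sG=\ord G_0$ for all $s>0$, which gives $\ord G_1\ge\ord G_0$.
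\end{proof}

\begin{proof}[Proof of Theorem \ref{size}]
We prove $w\ge ch$ along a curve by induction on $N$. Objects for another dimension vector carry it as an index.

We first record a factorization. Let $d=d^1+\dots+d^s$, and suppose that $M$ has a finite non-zero number of filtrations with these subquotient dimensions. A product of canonical basis elements of degrees $d^l$ is the direct image of a simple perverse sheaf on the irreducible variety of filtered representations. The map is generically finite, so the constant sheaf occurs once if all factors are constant, and otherwise not at all. Hence
\begin{equation}\label{factor}
c_{\bi^1\cdots\bi^s}=c_{\bi^1}\cdots c_{\bi^s}.
\end{equation}

\emph{Case 1: $\delta\to-\infty$.} Cut the Harder--Narasimhan filtration at all vertices with $\bar g_j\to\infty$. This gives $d=d^1+\dots+d^s$ with $s\ge2$. By \eqref{factor} and Lemma \ref{flags}, the polygons of the $d^l$ are the pieces of $P$, and $h=\prod h_{d^l}$. In \eqref{positive}, the region $|t-\bar t|\ge x^{-\eta}$ is smaller than any power of $x$, for every $\eta>0$. By Lemma \ref{flags}(ii), so are the words which miss one of the cuts. In the remaining region the $l$-th group of variables lies near $\tau_l=-\theta(d^l)/|d^l|$, far from the other groups. Therefore
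\begin{equation}\label{asym}
\cY\sim\gamma(\kappa)\,g(x)^\kappa\prod\nolimits_l\cY_{d^l},
\end{equation}
with a positive constant $\gamma$ and $g=\prod_{l<l'}(\tau_l-\tau_{l'})^{-(d^l,d^{l'})}$.

\emph{Case 2: $\delta\to\infty$ and $M$ is not $\theta$-stable.} All stable factors of $M$ have dimension in $\mathbb Qd$. By the structure of stable decompositions \cite[Sections 3, 4]{DW11}, \cite{Sc92}, we have $d=s\beta$ with $s\ge2$ and $(\beta,\beta)\in\{0,2\}$, and $M$ is a direct sum of $s$ general stable representations of dimension $\beta$. If $(\beta,\beta)=0$ they are pairwise non-isomorphic, and \eqref{factor} holds with $d^l=\beta$. If $(\beta,\beta)=2$ they are isomorphic and rigid. The filtrations then form the flag variety of $\C^s$, and \eqref{factor} acquires the factor $[s]_q!$.

By Lemma \ref{flags}, $h=h_\beta^s$, and a word which misses a multiple of $\beta$ has $h_\bi\le h/\delta$. Such words are negligible for small $\kappa$ by \eqref{words}. For the other words the variables form $s$ groups. The region where a gap inside a group exceeds $\delta^{-1/2}$ is smaller than any power of $x$. The region where a gap between groups is below $\delta^{-1/4}$ contributes $O(\delta^{-1/4}x^{-C\kappa}h)$. Elsewhere each group acts as one particle at its centre of mass, which in $\cY_\beta$ is an independent Gaussian of variance $1/(\kappa|\beta|)$. So \eqref{asym} holds with $g=1$. If $(\beta,\beta)=0$, then $\gamma$ is a positive constant. If $(\beta,\beta)=2$, Mehta's integral and the reflection formula give
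$$\gamma(\kappa)=C\,(\kappa|\beta|)^{\kappa s(s-1)/2}\prod_{j=1}^s\frac{\Gamma(\kappa)}{\Gamma(j\kappa)}.$$

In both cases $\gamma(\kappa)=e^{s_0\kappa}(c+o(1))$ as $\kappa\to\infty$ in $\Re\kappa\ge0$, with real $s_0$ and $c>0$. By induction and Lemma \ref{upper}, the leading term of $f_{d^l}(-\kappa)$ is $\varphi_l(-\kappa)x^{\ord h_{d^l}}$, where $\varphi_l\in\cQ$ has a non-zero limit at infinity. Since $f(-\kappa)$ behaves like a power of $x$, \eqref{asym} shows that its leading term is
$$e^{s_1\kappa}\gamma(\kappa)\prod\nolimits_l\varphi_l(-\kappa)\cdot x^{\ord h-\kappa E}$$
for some real $s_1$ and $E$. This identity of coefficients extends analytically to the half-plane. A non-zero polynomially bounded holomorphic function in a half-plane cannot decay exponentially along its boundary. So Proposition \ref{frob}(i) forces $E=0$. The coefficient is then a non-zero element of $\cQ$, hence asymptotic to a multiple of a power of $\kappa$. This gives $s_0+s_1=0$, and the limit is non-zero. By Proposition \ref{frob}(iii) this limit is the coefficient of $x^{\ord h}$ in $w$. So $w\ge ch$.

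\emph{Case 3: $\delta$ is bounded.} By Lemma \ref{harnack}(i), the supremum of $w(\theta+\xi)/w(\theta)$ over $\delta(\theta)\ge-\rho$, $|\xi|\le\rho$ is finite. It is semialgebraic in $\rho$, and hence at most $C(1+\rho)^C$. The function $h$ has the same property, since the $\varepsilon_j$ are Lipschitz. Choose $\xi$ with $\xi(d)=0$ which is negative on a vector $\beta$ attaining $\delta$. For every rational $\eta>0$, the curve $\theta+x^{-\eta}\xi$ falls under Case 1. Hence $\ord(w/h)\le C\eta$, and we let $\eta\to0$.

\emph{Case 4: $\delta\to\infty$ and $M$ is $\theta$-stable.} Integrating Lemma \ref{harnack}(ii) along rays gives $w(\theta)\asymp\delta^{1-N}w(\theta/\delta)$. The same holds for $h$, and the curve $\theta/\delta$ falls under Case 3.
\end{proof}

\section{Removing the Gaussian factor}
Call $\theta\in\fa$ \emph{regular} if $\theta(d)=0$ and $\theta(B)\ne0$ for all $\emptyset\ne B\subsetneq I$. For regular $\theta$ with $\delta>0$, put $h_\infty=\max_\bi\prod_{j<N}\theta(\beta_j)^{-1}$, the maximum being over the generic words.

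\begin{theorem}\label{quiver}
There is $k_0$, depending only on the quiver and on $d$, such that for $k\ge k_0$ and all regular $\theta$ the limit
$$V(k,\theta)=\lim_{R\to\infty}R^{N-1-k\nu}\ip{\one,X(k,R\theta)}$$
exists. It is zero if $\delta<0$. If $\delta>0$, then
$$V(k,\theta)=e^{kS_\infty(\theta)}w_\infty(\theta)\big(1+O(1/k)\big)>0$$
uniformly in $\theta$, where $S_\infty$ is real and $w_\infty\asymp h_\infty$.
\end{theorem}
\begin{proof}
If $\delta<0$, then $S(R\theta)\le-cR^2$ for large $R$ by Lemma \ref{upper}, and $V=0$. Let $\delta>0$. By \eqref{positive}, $\cY(R\theta)\asymp R^{1-N-\kappa\nu}$. By Theorem \ref{size} and Lemma \ref{upper}, $f(-\kappa,R\theta)\asymp R^{1-N}$. Hence $S(R\theta)=\nu\log R+S_\infty(\theta)+o(1)$, and it remains to study $R^{N-1}f(k,R\theta)$.

\emph{The limiting system.} Let $m_s$ be the component of $m(k,R\theta)$ with $s$ blocks, and put $D=D_\theta(\theta)$. Then $D$ vanishes for $s=1$ and is positive definite for $s\ge2$. We have
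$$\partial_Rm=k(-RD+L_\theta+L_\theta^*-S')m,\qquad S'=\partial_RS(R\theta).$$
The number $S'$ is an eigenvalue of $H_\theta(R\theta)$. For large $R$ all eigenvalues are either $O(1)$ or at most $-cR$. Since $S'$ is continuous and tends to $0$, it is $O(1)$ locally uniformly in $\theta$. By Proposition \ref{frob} and Vitali's theorem, $m\to m_\infty(k,\theta)$, and $m_\infty$ is bounded in $\cQ$ uniformly in $\theta$. For real $k$ we apply Duhamel's formula to the components with at least $s$ blocks, forwards if $k>0$ and backwards from infinity if $k<0$. By induction on $s$ this gives
$$m_s=O(R^{1-s})\ \text{ locally uniformly in }\theta,\qquad R^{s-1}m_s\to(D^{-1}L_\theta^*)^{s-1}m_\infty.$$
In particular $R^{N-1}f\to Wm_\infty$, with the linear form $W=\ip{\one,(D^{-1}L_\theta^*)^{N-1}\,\cdot\,}$.

Put $\Pi_\infty=m_\infty(k)\otimes m_\infty(-k)$. Integrate the equation for $\Pi(R\theta)$ along segments in $\theta$ and pass to the limit by dominated convergence. For $\xi(d)=0$ we obtain
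\begin{equation}\label{fuchs}
\partial_\xi\Pi_\infty=k[H_\xi^\infty,\Pi_\infty],\qquad H_\xi^\infty=L_\xi D^{-1}L_\theta^*=\sum_B\frac{\xi(B)}{\theta(B)}\Theta_B,
\end{equation}
with constant symmetric operators $\Theta_B$. This extends to complex $k$ by analyticity. By Proposition \ref{frob}(iii) and Theorem \ref{size}, all coefficients of the expansion of $W\Pi_\infty$ in $1/k$ are $O(h_\infty)$. The leading one is $w_\infty\ip{v_\infty,\cdot}$, where $v_\infty=\lim v(R\theta)$ and $w_\infty=\lim R^{N-1}w(R\theta)\asymp h_\infty$.

\emph{Uniformity.} The regular $\theta$ with $\delta>0$ form finitely many open polyhedral cones. Subdivide them into simplicial cones. On each of these, every $|\theta(B)|$ is a linear form with non-negative coefficients in the coordinates. Order the coordinates, normalize the largest to $1$, and make monomial substitutions. This covers all rays by finitely many cubes $(0,1]^p$ with the following properties. Each $|\theta(B)|$ and each non-zero eigenvalue of $D$ is a monomial times a positive analytic function on $[0,1]^p$, and $h_\infty$ is comparable to a Laurent monomial. By homogeneity it suffices to work on one cube.

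There \eqref{fuchs} reads $x_j\partial_j\Pi_\infty=k[B_j+x_jB_j'(x),\Pi_\infty]$, with $B_j$ constant and symmetric and $B_j'$ analytic on the closed cube. Lemma \ref{smooth} bounds each pure derivative of $\Pi_\infty$ by a power of $k$, uniformly in the other variables. On a cube, this also bounds the mixed derivatives. By the interpolation argument of that lemma, the expansion of $\Pi_\infty$ holds in $C^L([0,1]^p)$ for every $L$.

Choose a monomial $x^M$ such that $x^MW$ is analytic and $x^Mh_\infty\asymp x^e$ with $e\ge0$. Fix positive values of all variables but $x_j$. By Proposition \ref{frob}, the Taylor coefficients of $x^MW\Pi_\infty$ at $x_j=0$ belong to $\cQ$. Those of order below $e_j$ have zero asymptotic series, so they vanish identically. The identification with Taylor coefficients holds for all $k$ above a bound depending only on $B_j$ and $e_j$. Taylor's formula, applied in each variable, therefore gives
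$$W\Pi_\infty=w_\infty\ip{v_\infty,\cdot}+O(h_\infty/k)$$
uniformly on the cube. Evaluate this at $v_\infty$. Since $\ip{m_\infty(-k),v_\infty}=1+O(1/k)$ and $w_\infty\asymp h_\infty$, we get $Wm_\infty(k)=w_\infty(1+O(1/k))$.
\end{proof}

\section{The product formula of type A}
Let $n\ge2$. We write $J$ for the Bessel function of multiplicity $k$ in any number of variables, $\Delta(x)=\prod_{i<j}(x_i-x_j)$, $\Sigma x=\sum x_i$ and $\R_0^n=\{\Sigma x=0\}$. For $a,b,c$ with distinct coordinates, define
\begin{equation}\label{K}
K(a,b,c)=\int_{\R^n_0}J(a,-ix)J(b,-ix)J(c,-ix)\,|\Delta(x)|^{2k}\,\mathrm dx.
\end{equation}

\begin{lemma}\label{conv}
For $k\ge n+4$, the integral \eqref{K} converges absolutely and locally uniformly. Moreover $J(a,i\,\cdot)J(b,i\,\cdot)\in L^2(\R^n_0,|\Delta|^{2k})$.
\end{lemma}
\begin{proof}
The Dunkl heat kernel satisfies $h_s(x,y)\le C\big(\int_{|z-x|<\sqrt s}|\Delta(z)|^{2k}\mathrm dz\big)^{-1}$, see \cite{ADH19}. Its spectral representation, used on $\R_0^n$, gives
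$$\int_{|x|\le T}|J(a,ix)|^2|\Delta(x)|^{2k}\,\mathrm dx\le CT^{n-1}\qquad(T\ge1),$$
locally uniformly in $a$. Next we use the recursion, cf.\ \cite{A14},
$$J(c,z)=C\,\Delta(c)^{1-2k}\int e^{z_n(\Sigma c-\Sigma c')}J(c',(z_1,\dots,z_{n-1}))\,\Delta(c')\prod_{i,j}|c_i-c_j'|^{k-1}\,\mathrm dc',$$
where $c'$ interlaces $c$. Integrating by parts $n+1$ times in the direction $(1,\dots,1)$ yields $|J(c,ix)|\le C(1+|x_n|)^{-n-1}$ on $\R^n_0$. By symmetry we may replace $|x_n|$ by $|x|$. Both claims follow by summing over dyadic shells.
\end{proof}

Take the quiver with one central vertex of dimension $n$ and three legs with dimensions $1,\dots,n-1$, all arrows pointing towards the centre. Let $a,b,c$ be strictly decreasing with $\Sigma a+\Sigma b+\Sigma c=0$. Define $\theta$ to be $-(a_n+b_n+c_n)$ at the centre and $a_{j+1}-a_j$ at the $j$-th vertex of the first leg, and likewise with $b$ and $c$ on the other legs. Then $\theta(d)=0$. As $d$ is indivisible, $\theta$ is regular outside finitely many hyperplanes. By Klyachko's theorem \cite{Kl98}, there are Hermitian matrices with spectra $a,b,c$ and sum zero if and only if a general triple of flags is semistable, that is, if and only if $\delta\ge0$.

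\begin{proposition}\label{ident}
For regular $\theta$ and $k\ge\max(k_0,n+4)$, the numbers $K(a,b,c)$ and $V(k,\theta)$ have the same sign in $\{-1,0,1\}$.
\end{proposition}
\begin{proof}
Since $K$ is homogeneous, we may evaluate $V$ at $\theta/k$. Rescaling shows that $V$ is a positive multiple of $\lim_{\lambda\to0}\lambda^{1/2}Z_\lambda$, where
$$Z_\lambda=\int\prod_{u\to u'}\ \prod_{u(i)=u,\,u(j)=u'}(t_j-t_i)^{-k}\prod_u|\Delta(t^u)|^{2k}\,e^{\ip{\theta,t}+\lambda\ip{t,t}/2}\,|\mathrm dt|.$$
The variables $t^u$ of each vertex lie on one vertical line, and the real parts increase towards the centre.

For $z\in\C^{l+1}$ and $y\in\C^l$ with $\Re z_i>\Re y_j$, we have the Cauchy identity
$$\prod_{i,j}(z_i-y_j)^{-k}=C\int_{\R_+^l}J((s,0),-z)\,J(s,y)\prod_js_j^{2k-1}|\Delta(s)|^{2k}\,\mathrm ds,\qquad C>0,$$
see \cite{Su16}. It also follows from the Laplace transform of Jack polynomials in \cite{BR23}. Furthermore,
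$$|\Delta(s)|^{2k}\int_{i\R^l}J(s',-y)J(s,y)e^{\lambda\ip{y,y}/2}|\Delta(y)|^{2k}\,|\mathrm dy|$$
is a constant multiple of the symmetrized Dunkl heat kernel. It is the density of a probability measure which lies within $O(\sqrt\lambda)$ of the orbit of $s'$, with Gaussian tails \cite{ADH19}.

We now integrate along the first leg. The $l$-th vertex turns $J(s,-y)$ into a positive mixture of the functions $J((s^+,0),-z)$. Here $s^+$ arises from $s+(a_l-a_{l+1})(1,\dots,1)$ by this Gaussian perturbation, and it is weighted by $\prod_j(s_j^+)^{2k-1}$ on $\R_+^l$. So the leg produces $\int J(a'-a_n(1,\dots,1),-z)\,\mathrm d\nu_\lambda(a')$. The measure $\nu_\lambda$ is positive, its mass tends to a positive limit, and it lies within $O(\sqrt\lambda)$ of $a$ with Gaussian tails. The other legs are treated in the same way.

The central integral now splits along $\R(1,\dots,1)\oplus\R_0^n$ and gives
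$$\lambda^{1/2}Z_\lambda=C\int e^{-(\Sigma a'+\Sigma b'+\Sigma c')^2/(2n\lambda)}K_\lambda(a',b',c')\,\mathrm d\nu_\lambda(a')\,\mathrm d\nu_\lambda(b')\,\mathrm d\nu_\lambda(c').$$
Here $K_\lambda$ is \eqref{K} with the additional factor $e^{-\lambda|x|^2/2}$. It is bounded by a power of $1/\lambda$ everywhere. By Lemma \ref{conv} it converges uniformly to the continuous function $K$ near $(a,b,c)$. Hence $\lambda^{1/2}Z_\lambda=A_\lambda K(a,b,c)+o(1)$, where $A_\lambda$ stays between two positive constants.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $k\ge\max(k_0,n+4)$. Since $J(a+s(1,\dots,1),z)=e^{s\Sigma z}J(a,z)$, we may assume $a,b\in\R_0^n$. Suppose first that $(a,b)$ avoids the finitely many hyperplanes on which $a$ or $b$ has equal coordinates, or on which $\theta$ fails to be regular for all $c$.

By Lemma \ref{conv} and the Plancherel theorem for the Dunkl transform \cite{dJ93}, the product $J(a,i\,\cdot)J(b,i\,\cdot)$ is the transform of a positive multiple of the $L^2$-function $c\mapsto K(a,b,-c)$ on $\R_0^n$. By Proposition \ref{ident} and Theorem \ref{quiver}, the restriction of this function to $C_+$ is positive almost everywhere on $\mathrm{Horn}(a,b)$ and zero almost everywhere outside. This proves \eqref{PF} with a positive measure whose support is $\mathrm{Horn}(a,b)$, first for imaginary $z$ and then for all $z$. Taking $z=0$ shows that the mass is one.

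Arbitrary $a,b\in C_+$ are limits of such pairs. The corresponding probability measures have uniformly bounded supports, so a subsequence converges weakly. The limit satisfies \eqref{PF}. It is supported in $\mathrm{Horn}(a,b)$, because the set of Horn triples is closed. Uniqueness follows from the injectivity of the Dunkl transform on measures.
\end{proof}

\end{document}
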